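\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newc\ommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Da}{\mathrm{Diff}^{1+\alpha}_{\omega}(M)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hyperbolicity or bunching]{Hyperbolicity or bunching for generic $C^{1+\alpha}$ symplectic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

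\begin{abstract}
We study the Lyapunov exponents of symplectic diffeomorphisms in topologies between $C^1$ and $C^2$. Let $0<\alpha<2/5$. In every dimension $2d$, a generic element of the $C^{1+\alpha}$ closure of the smooth symplectic diffeomorphisms either is Anosov or satisfies $2\lambda_d\le\alpha\lambda_1$ almost everywhere, where $\lambda_1\ge\dots\ge\lambda_d$ are the non-negative exponents. We also prove that every non-hyperbolic homoclinic class produces a homoclinic tangency after a $C^{1+\alpha}$-small perturbation.
\end{abstract}

\maketitle

\section{Introduction}

The theory of non-uniform hyperbolicity, founded by Pesin \cite{P} and Katok \cite{K}, describes a conservative diffeomorphism on the set where no Lyapunov exponent vanishes. It requires the derivative to be H\"older continuous. A basic question is therefore whether the exponents survive perturbations that are small in a $C^{1+\alpha}$ topology.

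In the $C^1$ topology they do not. Following a program of Ma\~n\'e \cite{Ma}, and after the works \cite{B1,BV1}, Bochi \cite{B2} proved that a $C^1$-generic symplectic diffeomorphism either is Anosov or has a zero exponent at almost every point. See also \cite{ACW}. These perturbations rotate directions by a fixed small angle on arbitrarily small scales, so they give no control of any H\"older norm of the derivative.

With two derivatives the picture changes. Berger and Carrasco \cite{BC} found non-Anosov diffeomorphisms that are $C^2$-robustly non-uniformly hyperbolic. Building on \cite{M}, Liang, Marin and Yang \cite{LMY1} proved that non-uniform hyperbolicity is $C^2$-open in a class of accessible partially hyperbolic symplectic maps with two-dimensional center. In \cite{LMY2} they showed that on $C^2$-bounded subsets of this class it is even $C^1$-open, and that the center exponents are continuous on an open and dense set. Their results assume a \emph{bunching} condition: the center derivative must be close to conformal, compared with the strong rates. If $\lambda_1\ge\dots\ge\lambda_d\ge0$ are the non-negative exponents, then $\alpha$-bunching in the sense of \cite{LMY2} implies $2\lambda_d<\alpha\lambda_1$. For linear cocycles over a fixed shift, examples of Bocker and Viana \cite{BoV} and of Butler \cite{Bu} show that continuity can fail without bunching.

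We prove that, away from Anosov systems, this inequality is forced on generic diffeomorphisms. No partial hyperbolicity, accessibility or ergodicity is assumed.

\begin{teoA}
Let $0<\alpha<2/5$. A $C^{1+\alpha}$-generic symplectic diffeomorphism of a closed connected manifold of dimension $2d$ either is Anosov or satisfies $2\lambda_d\le\alpha\lambda_1$ almost everywhere.
\end{teoA}

Genericity is understood in the closure of the smooth maps. Bochi's dichotomy is the formal limit $\alpha=0$. For $d=1$ the inequality just says that the exponents vanish. For $d\ge2$ it gives an explicit ceiling on the amount of non-uniform hyperbolicity that can be robust.

Consider, for instance, a non-uniformly hyperbolic map in the class of \cite{LMY2} which is not a limit of Anosov maps. Its center exponents are $\pm\lambda_d$. By Theorem A they are discontinuous in the $C^{1+\alpha}$ topology as soon as $\alpha<\min\{2/5,2\lambda_d/\lambda_1\}$. Thus the $C^2$ bound in the continuity theorem of \cite{LMY2} cannot be replaced by a $C^{1+\alpha}$ bound with $\alpha$ small.

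Theorem A follows from two independent results. The first holds in the whole range between $C^1$ and $C^2$.

\begin{teoB}
Let $0<\alpha<1$. If a $C^{1+\alpha}$-generic symplectic diffeomorphism satisfies $2\lambda_d>\alpha\lambda_1$ on a set of positive volume, then it has a homoclinic class of positive volume which is robustly free of homoclinic tangencies.
\end{teoB}

The second carries to a H\"older topology, in every dimension, the alternative between hyperbolicity and tangencies that underlies Newhouse's $C^1$ theorem on symplectic maps \cite{N1}.

\begin{teoC}
Let $0<\alpha<2/5$. Every non-hyperbolic homoclinic class of a smooth symplectic diffeomorphism produces a homoclinic tangency after an arbitrarily $C^{1+\alpha}$-small perturbation.
\end{teoC}

The bound $2/5$ comes only from Theorem C. We do not claim that it is optimal, nor do we prove that the constant in $2\lambda_d\le\alpha\lambda_1$ is optimal.

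\section{Preliminaries and Statements}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2d$, with normalized volume $\mu$ and a compatible Riemannian metric. All diffeomorphisms are symplectic, and \emph{smooth} means $C^\infty$. On $\R^{2d}$ we write $J(x,y)=(-y,x)$ and $\omega(v,w)=\langle Jv,w\rangle$, and the Hamiltonian vector field of $\ell$ is $J\nabla\ell$.

We use two facts from linear algebra. A symplectic linear map satisfies $\|\wedge^jA^{-1}\|=\|\wedge^jA\|\ge1$. The distance from a vector $v$ to a Lagrangian subspace $F$ is the maximum of $|\omega(v,w)|$ over unit vectors $w\in F$.

\begin{defn}
For $0<\alpha<1$, let $\Da$ be the closure of the smooth symplectic diffeomorphisms in the $C^{1+\alpha}$ topology.
\end{defn}

This is a Baire space. By \cite{Z}, it contains every $C^2$ symplectic diffeomorphism.

The Lyapunov exponents of $f$ at $x$ are $\pm\lambda_i(f,x)$, with $\lambda_1\ge\dots\ge\lambda_d\ge0$. For $0\le j\le d$ put
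\[
\Sigma_j=\lambda_1+\dots+\lambda_j,\qquad \phi_j^N(f,x)=\frac1N\log\|\wedge^jDf^N(x)\|,\qquad L(f)=\int\Sigma_d\,d\mu .
\]
Then $\phi_j^N\to\Sigma_j$ almost everywhere. The function $f\mapsto\int\Sigma_j\,d\mu=\inf_N\int\phi_j^N\,d\mu$ is upper semicontinuous. By Pesin's formula, $L(f)$ is the metric entropy.

\begin{defn}
We denote by $\cR_\alpha\subset\Da$ the set of common continuity points of the functions $f\mapsto\int\Sigma_j(f,x)^2\,d\mu$, $1\le j\le d$.
\end{defn}

Lemma \ref{l:usc} shows that $\cR_\alpha$ is residual.

Let $\cO$ be a hyperbolic periodic orbit of $f$, and $\cO_g$ its continuation for $g$ near $f$. The \emph{homoclinic class} $H(\cO)$ is the closure of the set of transverse intersections of $W^s(\cO)$ and $W^u(\cO)$. A non-transverse intersection is a \emph{homoclinic tangency}. The \emph{ergodic homoclinic class} $\Lambda(\cO)$ is the set of regular points $x$ whose Pesin manifolds $W^s(x)$ and $W^u(x)$ meet $W^u(\cO)$ and $W^s(\cO)$, respectively, transversely.

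The precise statements are as follows.

\begin{teoA}
Let $0<\alpha<2/5$. There is a residual subset of $\Da$ in which every $f$ either is Anosov or satisfies
\[
2\lambda_d(f,x)\le\alpha\,\lambda_1(f,x)\qquad\text{for $\mu$-almost every }x .
\]
\end{teoA}

\begin{coro}
Let $0<\alpha<2/5$ and suppose that $f\in\Da$ is not a limit of Anosov maps. There are smooth $g_k\to f$ with
\[
\limsup_k\int\lambda_d(g_k,x)\,d\mu\le\frac\alpha2\int\lambda_1(f,x)\,d\mu .
\]
If $2\int\lambda_d(f,x)\,d\mu>\alpha\int\lambda_1(f,x)\,d\mu$, then the metric entropy is discontinuous at $f$.
\end{coro}

\begin{teoB}
Let $0<\alpha<1$ and $f\in\cR_\alpha$, and suppose that $2\lambda_d>\alpha\lambda_1$ on a set of positive measure. Then $f$ has a hyperbolic periodic orbit $\cO$ and a neighborhood $\cU$ in $\Da$ such that, for every smooth $g\in\cU$, we have $\mu(H(\cO_g))>0$ and $\cO_g$ has no homoclinic tangency.
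\end{teoB}

\begin{teoC}
Let $0<\alpha<2/5$. Let $g$ be smooth and let $\cO$ be a hyperbolic periodic orbit such that $H(\cO)$ is not a hyperbolic set. Then $g$ is a $C^{1+\alpha}$ limit of smooth maps that coincide with $g$ near $\cO$ and for which $\cO$ has a homoclinic tangency.
\end{teoC}

\subsection{Known results}
We use the following facts about $C^{1+\alpha}$ symplectic diffeomorphisms.

\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item\label{P1} If $\mu(\Lambda(\cO))>0$, then $\Lambda(\cO)$ is an ergodic component of $\mu$ with $\lambda_d>0$. The set $\{\lambda_d>0\}$ is, modulo zero, a countable union of such components \cite{P,RRTU}.

\item\label{P2} Each such component can be written as $\Lambda(\cO)$ with the exponents of $\cO$ arbitrarily close to those of the component. If $\mu(\Lambda(\cO))>0$, then for almost every $x\in\Lambda(\cO)$ the local manifolds $W^s_{loc}(x)$ and $W^u_{loc}(x)$ are $C^1$ limits of disks in $W^s(\cO)$ and $W^u(\cO)$. In particular $\Lambda(\cO)\subset H(\cO)$ modulo zero. These are consequences of Katok's closing lemma and the inclination lemma \cite{K,WS}; see \cite[Section 2]{BCS1}.

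\item\label{P3} Given $\alpha,\chi,C_0>0$, there is $\eps>0$ such that for all $K,\theta>0$ there is $r>0$ with the following property. Suppose that $\|g^{\pm1}\|_{C^{1+\alpha}}\le C_0$ and that the orbit of $x$ carries an invariant splitting $E^s\oplus E^u$ with
\[
\|Dg^k|E^s(g^nx)\|,\ \|Dg^{-k}|E^u(g^nx)\|\le Ke^{-\chi k+\eps|n|}\qquad(k\ge0,\ n\in\Z).
\]
Then $W^s(x)$ and $W^u(x)$ contain disks of radius $r$ centered at $x$ whose tangent spaces are $\theta$-close to $E^s(x)$ and $E^u(x)$. This is the stable manifold theorem on Pesin blocks \cite{P,BP}.

\item\label{P4} Let $g$ be smooth, let $\Lambda$ be a component as in \ref{P1}, and let $\eps>0$. Let $\Delta$ be a smooth $d$-disk which is met transversely by $W^u(x)$ for a positive measure set of $x\in\Lambda$. Then there is a compact set $K^u\subset\Delta$ of positive $d$-volume, and a $C^1$-continuous family of disjoint disks crossing $\Delta$ transversely at the points of $K^u$. Each disk lies in the unstable manifold of a Birkhoff generic point of $\Lambda$. For $y$ in one of the disks, with tangent space $E^u(y)$, and for all $y'\in M$ and $n\ge0$,
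\begin{equation}\label{e:pesin}
\begin{gathered}
\|Dg^{-n}|E^u(y)\|\le Ce^{-(\lambda_d-\eps)n},\qquad \|\wedge^jDg^{-n}(y)\|\le Ce^{(\Sigma_j+\eps)n}\quad(j\le d),\\
\|\wedge^dDg^{-n}(y)\|\ge C^{-1}e^{(\Sigma_d-\eps)n},\\
\dist(g^{-n}y,g^{-n}y')\le Ce^{(\lambda_1+\eps)n}\dist(y,y').
\end{gathered}
\end{equation}
The holonomy from $\Delta$ to a nearby smooth transversal is absolutely continuous, and its Jacobian tends to $1$ uniformly as the transversal converges smoothly to $\Delta$. The conditional measures of $\mu$ on the disks have densities whose logarithms are uniformly equicontinuous. The same holds for stable manifolds.

The estimates \eqref{e:pesin} are read off in Lyapunov charts over a Pesin block; the last one is trivial once $y'$ may have left the charts. The remaining assertions are Pesin's absolute continuity theorem. See \cite[Chapters 7--9]{BP}.

\item\label{P5} A smooth conservative diffeomorphism of a closed connected manifold having a compact hyperbolic set of positive volume is Anosov \cite{BV2}.
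\end{enumerate}

We also use two local perturbations, obtained by cutting off generating functions.

\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item\label{L1} An affine symplectic map close to the identity agrees, on the concentric half of a given ball, with a diffeomorphism that is supported in the ball and $C^\infty$-close to the identity.
\item\label{L2} A smooth symplectic germ tangent to the identity at a fixed point agrees near that point with a diffeomorphism supported in a ball of radius $r$ and $O(r^{1-\alpha})$-close to the identity in the $C^{1+\alpha}$ topology.
\end{enumerate}

\subsection*{Strategy of the proofs}
Section \ref{s:tan} deals with Theorem C. A non-hyperbolic class contains homoclinic orbits whose Green operator has large norm $G$. We rotate the derivative, always in the positive direction, by about $1/G$ at about $G$ points of such an orbit. These points may be extremely close to one another, so the perturbation cannot fix them. We let the orbit move, and use Brouwer's theorem to make the perturbation follow it. The Birman--Schwinger principle from spectral theory then detects the tangency.

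Section \ref{s:unif} shows that near $f\in\cR_\alpha$ a fixed periodic orbit carries an ergodic component of definite measure. Continuity of exponents is used in a similar way to obtain uniform Pesin blocks in \cite{BCS2}.

Sections \ref{s:match} and \ref{s:loss} show that a tangency allows a definite loss of entropy. After flattening the tangency, as in \cite{N2}, we find thin regions where the Pesin bundles $E^u$ and $E^s$ nearly share a line. These bundles are $\beta$-H\"older for every $\beta<\min\{1,2\lambda_d/\lambda_1\}$. If $\alpha<\beta$, a $C^{1+\alpha}$-small perturbation makes them share a line, up to any prescribed error, on most of the region. This step is a symplectic version of the Lusin-type theorems for gradients of Alberti \cite{Al} and Balogh \cite{Ba}. The loss of entropy then comes from the cancellation mechanism of Ma\~n\'e and Bochi \cite{B1,BV1}, once we know that the region is the base of a tower of definite measure.

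\section{Creation of tangencies}\label{s:tan}

Fix a smooth map $g$ and a hyperbolic periodic orbit $\cO$. In this section, constants $C,C_i$ depend only on $g$, $\cO$ and $\alpha$. Choose Darboux charts centered at the points of $M$, of uniform size, with uniformly bounded derivatives, and isometric at the center.

\subsection{The Green operator}
Let $(z_n)_{n\in\Z}$ be a transverse homoclinic orbit of $\cO$. Let $g_n$ be $g$ read in the charts at $z_n$ and $z_{n+1}$, and let $L_n=Dg_n(0)$. Define $U$ on $\ell^2(\Z,\R^{2d})$ by $(Uv)_{n+1}=L_nv_n$. The closure of the orbit is a hyperbolic set, so $U-1$ is invertible. Put
\[
\cK=\tfrac12(U-1)^{-1}(U+1)J,\qquad G=\max\{1,\|\cK\|\}.
\]
The identity $U^*=JU^{-1}J^{-1}$ shows that $\cK$ is self-adjoint. Since $\cK=(\frac12+(U-1)^{-1})J$, we have $\|(U-1)^{-1}\|\le2G$.

Every symplectic matrix $T$ near the identity can be written as
\[
T=(1+JS/2)(1-JS/2)^{-1},
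\]
with $S$ symmetric and $JS=T-1+O(\|T-1\|^2)$. For a sequence of such matrices, regarded as a block diagonal operator,
\begin{equation}\label{e:cayley}
(UT-1)(1-JS/2)=(U-1)(1+\cK S).
\end{equation}

The next lemma uses the weights of Combes and Thomas \cite{CT}. Let $\kappa=1/(C_1G)$ with $C_1$ large, and define
\[
\|v\|_*=\sup_{k\in\Z}\big\|(e^{-\kappa|n-k|}v_n)_n\big\|_2 .
\]
Then $\|v\|_\infty\le\|v\|_*\le C\sqrt G\,\|v\|_\infty$.

\begin{lemma}\label{l:green}
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item On bounded sequences, $\|(U-1)^{-1}v\|_*\le4G\|v\|_*$.
\item If $G$ is bounded over all transverse homoclinic orbits, then $H(\cO)$ is hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating $U$ by a weight $e^{\pm\kappa|n-k|}$ changes it by at most $C\kappa\le1/(4G)$. So $U-1$ has an inverse of norm at most $4G$ in each weighted space. The decreasing weights give (a).

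Let $v=v^s+v^u$ be a vector placed at time $k$. Its image under $(1-U)^{-1}$ equals $Dg^{n-k}v^s$ for $n\ge k$ and $-Dg^{n-k}v^u$ for $n<k$. The increasing weights bound these vectors by $4Ge^{-\kappa|n-k|}|v|$. If $G$ is bounded, these estimates are uniform and pass to the closure.
\end{proof}

Since $\cO$ is hyperbolic, there are $m\ge1$ and an open neighborhood $V$ of $\cO$ such that
\begin{equation}\label{e:V}
|v|\le\tfrac1{200}\big(|Dg^mv|+|Dg^{-m}v|\big)\qquad\text{for every $v$ based in }V .
\end{equation}

\begin{lemma}\label{l:test}
Suppose that $G$ is large and that $-G$ belongs to the spectrum of $\cK$. Then there are a set $I$ of at most $CG$ times, with $z_n\notin V$ for $n\in I$, and a unit vector $w$ supported on $I$ such that $\|\cK w+Gw\|\le G/10$.
\end{lemma}

\begin{proof}
The operator
\[
\mathcal M=\frac1G(U-1)(\cK+G)=U-1+\frac1{2G}(U+1)J
\]
has bounded coefficients and couples only neighboring times. There are unit vectors $v$ with $\|\mathcal Mv\|$ arbitrarily small. For $\chi_k(n)=\max\{0,1-|n-k|/N\}$ we have
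\[
\sum_k\|\chi_kv\|^2\ge N/C,\qquad \sum_k\|\mathcal M\chi_kv\|^2\le CN\|\mathcal Mv\|^2+C/N .
\]
Normalizing a suitable $\chi_kv$, we get a unit vector $w$, supported on at most $2N$ times, with $\|\mathcal Mw\|\le C/N$. Take $N$ to be a large multiple of $G$. Then $\|\cK w+Gw\|\le2G^2\|\mathcal Mw\|\le G/50$ and $\|(U-1)w\|\le C/G$.

The last inequality gives $\|U^{\pm m}w\|\le1.1$ for large $G$. By \eqref{e:V}, the part of $w$ carried by the times with $z_n\in V$ has norm at most $0.011$. Remove this part and normalize.
\end{proof}

\subsection{Positive shears}
We now rotate the derivative at many points, with no assumption on their mutual distances. Fix smooth functions $\ell_1,\dots,\ell_k$ on $M$ that vanish near $\cO$ and satisfy $\sum_id\ell_i(v)^2\ge2|v|^2$ outside $V$.

\begin{lemma}\label{l:shear}
Let $\theta\ge0$, $\rho>0$ and $N\theta\rho$ be small, and let $y_1,\dots,y_N\in M$. There is a smooth diffeomorphism $h$, depending continuously on $(\theta,y_1,\dots,y_N)$ in the $C^1$ topology, with the following properties.
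\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item $h$ is the identity on a fixed neighborhood of $\cO$. Its distance to the identity is at most $CN\theta\rho$ in the $C^0$ norm, and at most $C(\theta\rho^{-\alpha}+N\theta\rho)$ in the $C^{1+\alpha}$ norm.
\item In the charts, $Dh(y)=1+JB(y)+O(\theta^2+N\theta\rho)$, where $B(y)$ is symmetric and $0\le B(y)\le C\theta$.
\item $B(y_n)\ge\theta$ in any chart whose center is outside $V$ and sufficiently close to $y_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_i^t$ be the Hamiltonian flow of $\ell_i$. For a smooth function $p_i\colon\R\to\R$, the map
\[
h_i(y)=\varphi_i^{\,p_i(\ell_i(y))}(y)
\]
is the time-one map of a function of $\ell_i$, so it is symplectic. In a chart,
\[
Dh_i=1+p_i'(\ell_i)\,J\,\nabla\ell_i\,\nabla\ell_i^{\,*}+O(\|p_i\|_\infty).
\]
We set $h=h_k\circ\dots\circ h_1$ and choose the $p_i$ successively. Let $s_n=\ell_i(h_{i-1}\cdots h_1(y_n))$. Convolve the indicator function of $\bigcup_n[s_n-\rho,s_n+\rho]$ with a standard mollifier supported in $[-\rho,\rho]$, and let $p_i'$ be $\theta$ times the result. Put $p_i(-\infty)=0$. Then
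\[
0\le p_i'\le\theta,\qquad p_i'(s_n)=\theta,\qquad |p_i''|\le C\theta/\rho,\qquad |p_i|\le2N\theta\rho .
\]
All the assertions follow, with $B=\sum_ip_i'\,\nabla\ell_i\nabla\ell_i^{\,*}$. The H\"older bound is obtained by interpolating between the bounds on $p_i'$ and $p_i''$.
\end{proof}

\begin{prop}\label{p:tan}
Let $0<\alpha<2/5$. If $\cO$ has a transverse homoclinic orbit with $G$ sufficiently large, then there is a smooth $h$, equal to the identity near $\cO$ and $O(G^{-1+5\alpha/2})$-close to it in the $C^{1+\alpha}$ topology, such that $\cO$ has a homoclinic tangency for $g\circ h$.
\end{prop}

\begin{proof}
One of $\pm G$ is in the spectrum of $\cK$. We treat the case of $-G$. In the other case, change the signs of $\cK$, of $S$ and of the functions $p_i$. Let $I$ and $w$ be given by Lemma \ref{l:test}, and put
\[
\theta_0=4/G,\qquad \eps=1/(10G),\qquad \rho=cG^{-5/2},
\]
where $c>0$ is a small constant. For $\theta\le\theta_0$ and $N=\#I$, the maps of Lemma \ref{l:shear} move points by at most $C_2\rho$ in the charts, and they have the required $C^{1+\alpha}$ size. There is a finite set $F\subset\Z$ such that they are the identity on a ball of fixed radius around $z_n$ for all $n\notin F$.

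\smallskip\noindent\emph{Pseudo-orbits.}
Let $\mathcal E$ be the compact convex set of sequences $e$ supported on $F$ with $|e_n|\le C_2\rho$. For $e\in\mathcal E$ consider the equation
\[
\zeta_{n+1}=g_n(\zeta_n+e_n).
\]
It has the form $(1-U)\zeta=Ue+Q(\zeta+e)$, where $Q(0)=0$ and $Q$ is $CR$-Lipschitz on the $\|\cdot\|_*$-ball of radius $R$. Also $\|e\|_*\le CcG^{-2}$. For $c$ small, Lemma \ref{l:green}(a) and the contraction principle give a solution $\zeta=\zeta(e)$, continuous in $e$, with
\[
\|\zeta\|_\infty\le\|\zeta\|_*\le Cc/G .
\]

Given $(\theta,e)\in[0,\theta_0]\times\mathcal E$, let $h$ be the map of Lemma \ref{l:shear} for the points $\zeta_n$, $n\in I$. Working in the chart at $z_n$, define
\[
e'_n=h(\zeta_n)-\zeta_n,\qquad T_n=L_n^{-1}\,Dg_n(\zeta_n+e_n)\,Dh(\zeta_n).
\]
Then $e'\in\mathcal E$. The symmetric matrices $S_n$ associated with $T_n$ satisfy
\[
\|S_n-B(\zeta_n)\|\le C(c/G+\rho+G^{-2})\le\eps
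\]
for $c$ small and $G$ large. In particular $S+\eps\ge0$.

\smallskip\noindent\emph{Detecting the tangency.}
Put $\cK'=(1-\eps\cK)^{-1}\cK$ and $R=(S+\eps)^{1/2}$, and let $\nu(\theta,e)$ be the minimum of the spectrum of the self-adjoint operator $R\cK'R$. This is a continuous function. Since
\[
1+\cK S=(1-\eps\cK)(1+\cK'R^2),
\]
Equation \eqref{e:cayley} shows that $UT-1$ is not invertible when $\nu=-1$.

If $\theta=0$, then $\|R\|^2\le2\eps$ and $\|\cK'\|\le G/0.9$, so $\nu>-1$.

Suppose $\theta=\theta_0$. The function $t/(1-\eps t)$ is $\frac54$-Lipschitz on $[-G,G]$, so $\|\cK'w+Gw/1.1\|\le G/8$. Hence $\langle\cK'w,w\rangle\le-G/2$. At the times in $I$ we have $R^2\ge\theta_0$. Thus $w=Ru$ with $\|u\|^2\le G/4$, and $\nu\le-2$.

\smallskip\noindent\emph{The fixed point.}
Let $\theta'$ be the point of $[0,\theta_0]$ closest to $\theta+\nu(\theta,e)+1$. By Brouwer's theorem, the map $(\theta,e)\mapsto(\theta',e')$ has a fixed point. By the two estimates above it has $0<\theta<\theta_0$, and therefore $\nu=-1$.

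Since $e'=e$, the sequence $\zeta$ is an orbit of $g\circ h$, with derivatives $L_nT_n$. For large $|n|$ it stays in a small neighborhood of $\cO$, and it is not contained in $\cO$. So it is homoclinic to $\cO$. It is not transverse, because $UT-1$ is not invertible.
\end{proof}

\section{Ergodic components of definite size}\label{s:unif}

\begin{lemma}\label{l:usc}
The set $\cR_\alpha$ is residual. For $f\in\cR_\alpha$ and $j\le d$,
\begin{equation}\label{e:L2}
\lim_{N\to\infty}\ \limsup_{g\to f}\ \|\phi_j^N(g,\cdot)-\Sigma_j(g,\cdot)\|_{L^2}=0 .
\end{equation}
In particular $\lambda_i(g,\cdot)\to\lambda_i(f,\cdot)$ in $L^2$ as $g\to f$, and $L$ is continuous at $f$.
\end{lemma}

\begin{proof}
By subadditivity, the conditional expectation of $\phi_j^N$ on the invariant sets is at least $\Sigma_j$. As $\Sigma_j$ is invariant and non-negative,
\[
\|\phi_j^N-\Sigma_j\|_{L^2}^2\le\|\phi_j^N\|_{L^2}^2-\|\Sigma_j\|_{L^2}^2 .
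\]
Hence $\|\Sigma_j\|_{L^2}^2=\inf_N\|\phi_j^N\|_{L^2}^2$ is upper semicontinuous, and its continuity points form a residual set. At such a point $f$, the right-hand side for $g$ converges to the right-hand side for $f$, which tends to $0$ as $N\to\infty$. This proves \eqref{e:L2}. The last assertion follows because $\phi_j^N(g,\cdot)\to\phi_j^N(f,\cdot)$ uniformly.
\end{proof}

\begin{prop}\label{p:unif}
Let $f\in\cR_\alpha$ satisfy $2\lambda_d>\alpha\lambda_1$ on a set of positive measure. There are a hyperbolic periodic orbit $\cO$, constants $m_0,\chi>0$ and a neighborhood $\cU$ of $f$ such that, for every $g\in\cU$,
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item $\mu(\Lambda(\cO_g))\ge m_0$;
\item the exponents of $\Lambda(\cO_g)$, and those of $\cO_g$, satisfy $2\lambda_d>\alpha\lambda_1$ and $\lambda_d>2\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{P1} and \ref{P2} there are $\cO$ and $\chi>0$ such that $\Lambda(\cO)$ has positive measure and (b) holds for $f$. The inequalities persist for $\cO_g$. Let $Y_g$ be the $g$-invariant set of points whose exponents satisfy them. By Lemma \ref{l:usc}, $\mu(\Lambda(\cO)\setminus Y_g)\to0$ as $g\to f$.

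Choose a compact set $X\subset\Lambda(\cO)$, of measure $2m_0>0$, on which the bundles $E^s_f,E^u_f$ are continuous, the approximation in \ref{P2} holds, and $\|Df^N|E^s_f\|,\|Df^{-N}|E^u_f\|\le1$ for all large $N$. Let $\theta$ be much smaller than the angle between these bundles on $X$.

On $Y_g$ put $\psi=-\frac1N\log|\det Dg^N|E^s_g|$. Then $\psi\le\phi_d^N$ and $\int_{Y_g}\psi=\int_{Y_g}\Sigma_d$. Moreover,
\[
\frac1N\log\|Dg^N|E^s_g\|\le\phi_{d-1}^N-\psi=-\lambda_d+(\phi_{d-1}^N-\Sigma_{d-1})+(\Sigma_d-\phi_d^N)+(\phi_d^N-\psi).
\]
By \eqref{e:L2}, the three terms in parentheses are small in $L^1(Y_g)$ if $N$ is large and $g$ is close to $f$. The same argument applies to $g^{-1}$. Therefore the set $Z\subset Y_g$ where
\[
\max\{\|Dg^N|E^s_g\|,\ \|Dg^{-N}|E^u_g\|\}>e^{-\chi N}
\]
has arbitrarily small measure.

Fix a small $\eps'>0$. By the maximal ergodic theorem, outside a set of measure $2\mu(Z)/\eps'$ we have
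\[
\#\{0\le i<n:\ g^{\pm iN}x\in Z\}\le\eps'n\qquad\text{for all }n\ge1 .
\]
Let $X_g$ be the set of points of $X\cap Y_g$ with this property. For $N$ large and $g$ close to $f$, we have $\mu(X_g)\ge m_0$. For $x\in X_g$, $i\in\Z$ and $k\ge0$,
\[
\|Dg^{kN}|E^s_g(g^{iN}x)\|\le\exp\big(-\chi kN+C\eps'N(|i|+k+1)\big),
\]
and similarly for $E^u_g$. Here $C$ depends only on $\chi$ and the $C^1$ norm of $f$. If $\eps'$ was chosen small enough, \ref{P3} applies with rate $\chi/2$ and a constant $K=K(N)$. It gives stable and unstable disks at $x$ whose radius $r$ does not depend on $g$.

Since $x\notin Z$, unit vectors $v\in E^s_g(x)$ and $w\in E^s_f(x)$ satisfy
\[
|\omega(v,w)|\le|Df^Nv|\,|Df^Nw|\le2e^{-\chi N}
\]
when $g$ is close to $f$. Both spaces are Lagrangian, so they are $\theta$-close if $N$ was chosen large. The same holds for the unstable spaces.

By \ref{P2} and compactness, there are finitely many disks in $W^u(\cO)$ with the following property: every disk of radius $r$ centered at some $x\in X$, with tangent spaces $2\theta$-close to $E^s_f(x)$, crosses one of them transversely. This persists for $g$ close to $f$, and the symmetric statement holds for $W^s(\cO)$. Thus $X_g\subset\Lambda(\cO_g)$ modulo zero, which proves (a). By \ref{P1} the exponents are constant on $\Lambda(\cO_g)$, and (b) follows from $X_g\subset Y_g$.
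\end{proof}

\section{Matching of Lagrangian fields}\label{s:match}

For Lagrangian subspaces $F,F'$ of $\R^{2d}=\mathbb C^d$, let $\Theta(F,F')$ be the smallest $|\theta|$ such that $e^{\theta J}F\cap F'\neq\{0\}$. Let $\sigma_F$ be the antilinear reflection fixing $F$. The intersection is non-trivial exactly when $e^{-2i\theta}$ is an eigenvalue of the unitary map $\sigma_F\sigma_{F'}$. Hence $\Theta$ is a Lipschitz function.

\begin{prop}\label{p:match}
Given $0<\alpha<\beta<1$ and $C_0,\eps_0>0$, there are $C,\delta_0>0$ with the following property. Let $Q\subset\R^{2d}$ be a cube of side $\delta\le\delta_0$. Let $F^u,F^s$ be Lagrangian fields on $Q$ that are $\beta$-H\"older with constant $C_0$ and satisfy $\Theta(F^u,F^s)\le C_0\delta^\beta$.

Then for every $\zeta>0$ there is a smooth diffeomorphism $h$, supported in the interior of $Q$, such that $\|h-\mathrm{id}\|_{C^{1+\alpha}}\le C\delta^{\beta-\alpha}$ and
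\[
\Theta\big(Dh(z)F^u(z),\,F^s(h(z))\big)\le\zeta
\]
outside a subset of $Q$ of relative measure at most $\eps_0$.
\end{prop}

The constant $C$ does not depend on $\zeta$.

\begin{proof}
Consider a cube with side $s$ and center $z_0$, and let $0<\kappa<1/4$. The \emph{core} of the cube is the concentric cube of side $(1-2\kappa)s$. Take a cutoff function $\chi$ supported in the open cube, equal to $1$ on the concentric cube of side $(1-\kappa)s$, and with $\|D^i\chi\|\le C(\kappa s)^{-i}$ for $i\le3$. Let $k$ be the time-one map of the Hamiltonian $\frac\theta2\chi(z)|z-z_0|^2$. If $|\theta|\kappa^{-2}$ is small, then $k$ is the rotation $e^{\theta J}$ about $z_0$ on the core, and
\begin{equation}\label{e:brick}
\|Dk-1\|_{C^\alpha}\le C|\theta|\kappa^{-3}s^{-\alpha}.
\end{equation}

We may assume $\eps_0<1/2$. Put $\kappa_i=\eps_0/(8d(i+1)^2)$. The only cube of generation $0$ is $Q$. The cubes of generation $i+1$ are obtained by dividing into $2^{2d}$ equal parts the cores, for $\kappa=\kappa_i$, of the cubes of generation $i$. The side $s_i$ of generation $i$ lies between $2^{-i-1}\delta$ and $2^{-i}\delta$. Each generation covers a proportion at least $1-\eps_0$ of $Q$.

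We construct maps $h_i$, starting from $h_0=\mathrm{id}$, such that on each cube of generation $i$ the map $h_i$ is an affine isometry with linear part of the form $e^{tJ}$, and
\begin{equation}\label{e:defect}
\Theta\big(Dh_iF^u,\,F^s\circ h_i\big)\le C's_i^\beta .
\end{equation}
Given $h_i$, choose in each cube of generation $i$ an angle $\theta$, with $|\theta|\le C's_i^\beta$, such that $e^{\theta J}Dh_iF^u$ meets $F^s\circ h_i$ at the center. If $\delta_0$ is small, then $|\theta|\kappa_i^{-2}$ is small for every $i$. Let $k_i$ be the corresponding map $k$ on each cube, and the identity elsewhere. Put $h_{i+1}=h_i\circ k_i$.

On each core, $h_{i+1}$ is an affine isometry. The left-hand side of \eqref{e:defect} for $h_{i+1}$ vanishes at the center of the core and is $\beta$-H\"older there, with a constant depending only on $C_0$ and $d$. This gives \eqref{e:defect} for $i+1$, with $C'=C'(C_0,d)$.

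On each cube of generation $i$ we have $Dh_{i+1}-Dh_i=e^{tJ}(Dk_i-1)$. This difference vanishes near the boundaries of the cubes and outside them. By \eqref{e:brick}, the $C^\alpha$ norms of the differences add up to at most
\[
C\sum_i\kappa_i^{-3}s_i^{\beta-\alpha}\le C\delta^{\beta-\alpha}.
\]
Take $h=h_i$ with $C's_i^\beta\le\zeta$.
\end{proof}

\section{Loss of entropy at a tangency}\label{s:loss}

\begin{prop}\label{p:loss}
There is $c_d>0$, depending only on $d$, with the following property. Let $0<\alpha<1$ and let $\cU\subset\Da$ be an open set on which the conclusions of Proposition \ref{p:unif} hold. Suppose that $\cO$ has a homoclinic tangency for some smooth map in $\cU$. Then there are a smooth $g\in\cU$ and smooth maps $g_j\to g$ in $\Da$ such that
\[
\limsup_jL(g_j)\le L(g)-c_d\,\chi\,m_0 .
\]
\end{prop}

The proof occupies this section. We write $\cO$ for all its continuations.

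\subsection{An affine model}
We make several small perturbations inside $\cU$, and call each new map $g$.

Let $p\in\cO$ have period $q$. By \ref{L2} we make $g^q$ linear near $p$. This moves compact parts of the invariant manifolds slightly in the $C^1$ topology, and \ref{L1}, applied in a fixed ball around a tangency point, restores the tangency. In Darboux coordinates $(x,y)\in\R^d\times\R^d$ near $p$ we now have
\[
g^q(x,y)=((D^*)^{-1}x,\,Dy),\qquad \|D^n\|=e^{-\chi_dn+o(n)},\qquad \|D^{-n}\|=e^{\chi_1n+o(n)},
\]
with $2\chi_d>\alpha\chi_1>0$. We take the linear region to be a product of balls, for norms in which $D^*$ and $D$ are contractions.

Choose points $z^-=(x_0,0)$ and $z^+=g^t(z^-)=(0,y_0)$ of the tangent orbit in this region, and a small ball $B$ around $z^-$. Using \ref{L1} and \ref{L2} inside $B$, we make $g^t$ affine near $z^-$, with linear part
\[
\Gamma=\begin{pmatrix}\mathsf a&\mathsf b\\ *&*\end{pmatrix},\qquad \ker\mathsf a=\R v,\qquad \Gamma(v,0)=(0,v').
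\]
Here we have changed $\Gamma$ slightly so that the kernel is a line and $v,v'$ are generic, in the sense that both $|(D^*)^nv|$ and $|D^nv'|$ equal $e^{-\chi_dn+o(n)}$. Since $\Gamma$ is symplectic,
\begin{equation}\label{e:sympl}
\langle\mathsf a\xi+\mathsf b\eta,v'\rangle=-\langle\eta,v\rangle\qquad\text{for all }\xi,\eta\in\R^d .
\end{equation}

For each large $n$, let $n'$ be the first integer with $|D^{n'}v'|\le|(D^*)^nv|$. Then $n'/n\to1$, and the vectors
\[
e=\frac{(D^*)^nv}{|D^{n'}v'|},\qquad e'=\frac{D^{n'}v'}{|D^{n'}v'|}
\]
satisfy $|e'|=1$ and $1\le|e|\le K$, where $K=\|D^{-1}\|$.

A short segment through $z^-$ in the direction $(v,0)$ is mapped by $g^t$ into $\{x=0\}$. Choose points $(x_j,0)\to z^-$ on it, with images $(0,y_j)$, and disjoint balls $B_j$ of radii $\ell_j$ centered at them, inside the region where $g^t$ is affine. Fix $c_0>0$ much smaller than $|x_0|$. Let $(c_j,c_j')$ be a sequence in which every pair of rational vectors of norm less than $c_0$ occurs infinitely often.

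Given an integer $n=n_j\ge1/\ell_j$, let $\hat z_j$ be the point near $(x_j,0)$ with
\[
g^t(\hat z_j)=((D^*)^{n'}c_j',\,y_j).
\]
By \ref{L1} there is a diffeomorphism supported in $B_j$ which, on the concentric half of $B_j$, is the translation taking $(x_j,D^nc_j)$ to $\hat z_j$. If the $n_j$ increase fast enough, the product $h_*$ of all these diffeomorphisms is smooth and $C^\infty$-close to the identity. Replace $g$ by $h_*\circ g$.

This is the map $g$ of Proposition \ref{p:loss}, and it is fixed from now on. Let $\Lambda=\Lambda(\cO)$ and let $\lambda_i$ be the exponents of $\Lambda$. The translations were inserted so that any two prescribed parts of the Pesin laminations of $g$, which we could not know in advance, are brought together infinitely often.

\subsection{The laminations}
Choose $\beta$ and $\eps>0$ with
\[
\alpha<\beta<\min\Big\{1,\frac{2\chi_d}{\chi_1}\Big\},\qquad \beta(\lambda_1+\eps)<2(\lambda_d-\eps),\qquad \eps<\frac{\lambda_d}6 .
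\]
By the definition and the invariance of $\Lambda$, we can apply \ref{P4} to the disks $\{x=0,\,|y|<c_0/2\}$ and $\{y=0,\,|x|<c_0/2\}$. We obtain unstable disks, which are graphs over $\{|x|\le r_1\}$ through the points of a set $\{0\}\times K^u$. We also obtain stable disks, which are graphs over $\{|y|\le r_1\}$ through the points of a set $K^s\times\{0\}$. The sets $K^u,K^s\subset\R^d$ are compact and have positive volume, and we may decrease $r_1$ at will.

\begin{lemma}\label{l:holder}
The tangent spaces to the stable disks form a $\beta$-H\"older Lagrangian field on their union. The same holds for the unstable disks.
\end{lemma}

\begin{proof}
The spaces are isotropic because they are contracted. Choose a smooth family of bilinear forms $\omega_{z,z'}\colon T_zM\times T_{z'}M\to\R$ equal to $\omega$ for $z=z'$. Since $g$ is smooth and symplectic,
\[
|\omega_{gz,gz'}(Dg\,w,Dg\,w')-\omega_{z,z'}(w,w')|\le C\dist(z,z')^\beta|w||w'|.
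\]
Let $w,w'$ be unit vectors tangent to stable disks at $z,z'$. Summing along the forward orbits and using \eqref{e:pesin},
\[
|\omega_{z,z'}(w,w')|\le C\dist(z,z')^\beta\sum_{n\ge0}e^{\beta(\lambda_1+\eps)n-2(\lambda_d-\eps)n}\le C\dist(z,z')^\beta .
\]
This bounds the distance between the two Lagrangian spaces.
\end{proof}

We now make the following choices, in this order. Put $\eps_0=1/100$, and let $\eps_1>0$ be small in terms of $d$ and $K$.

\smallskip\noindent(i) Choose density points $c_*$ of $K^u$ and $c_*'$ of $K^s$ such that $(0,c_*)$ does not belong to the compact set
\[
Y=\cO\cup\{g^i(0,c_*):i\ge1\}\cup\{g^i(z^-):i\in\Z\}\cup\{g^{-i}(c_*',0):i\ge0\}.
\]
Given $c_*'$, this excludes only countably many $c_*$.

\smallskip\noindent(ii) Choose $r>0$ much smaller than $c_0$ and than $\dist((0,c_*),Y)$, and rational vectors $c,c'$ within distance $r$ of $c_*,c_*'$, such that
\begin{equation}\label{e:dens}
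\vol\big(B(c,r)\setminus K^u\big)<\eps_1r^d,\qquad \vol\big(B(c',(K+1)r)\setminus K^s\big)<\eps_1r^d .
\end{equation}

\smallskip\noindent(iii) Let $P^u$ be the union of the unstable disks through the points of $K^u$ with $|y-c|\le2r$. Take $r_1$ so much smaller than $r$ that
\[
P^u\subset\cB:=\{|x|\le r_1,\ |y-c|\le3r\},
\]
and that on each disk the conditional density of $\mu$ with respect to $dx$ varies by a factor of at most $2$. By \eqref{e:pesin}, the $i$-th preimage of a disk has diameter at most $Cr_1e^{-\lambda_di/2}$. We require $Cr_1$ to be much smaller than $r$.

\smallskip\noindent(iv) Choose a Lipschitz function $\varphi\ge1_{\cB}$ with $\int\varphi\,d\mu\le2\mu(\cB)$. On each stable disk, the forward averages of $\varphi$ converge uniformly to a number at most $2\mu(\cB)/\mu(\Lambda)$. By Egorov's theorem we can shrink $K^s$, keeping it compact and keeping \eqref{e:dens}, so that the convergence is uniform on the union $P^s$ of the stable disks.

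\smallskip
From now on $j\to\infty$ along the indices with $(c_j,c_j')=(c,c')$, and $n=n_j$.

\subsection{Passages through the tangency}
For $z=\hat z_j+(\xi,\eta)$ define
\[
s=\langle\xi,v\rangle,\qquad \sigma=D^{-n}\eta,\qquad u=(D^*)^{-n'}(\mathsf a\xi+\mathsf b\eta),
\]
and let $u^\perp$ be the component of $u$ orthogonal to $e'$. Equation \eqref{e:sympl} gives
\begin{equation}\label{e:coord}
\langle u,e'\rangle=-\langle\sigma,e\rangle,\qquad (D^*)^{n'}u^\perp=\mathsf a\xi+\mathsf N\sigma,
\end{equation}
where $\mathsf N\sigma=\mathsf bD^n\sigma+\langle\sigma,e\rangle(D^*)^{n'}e'$. The norm of $\mathsf N$ is exponentially small in $n$. The map $\xi\mapsto(\langle\xi,v\rangle,\mathsf a\xi)$ is an isomorphism onto $\R\times(v')^\perp$ that does not depend on $j$. So $(s,\sigma,u^\perp)$ are affine coordinates. Define
\[
W=\{|s|\le\ell_j^2,\ |\sigma|\le r,\ |u^\perp|\le r\},
\]
and let $2W$ be the set obtained by doubling these bounds. The set $W$ is convex, has exponentially small measure, and contains a ball of radius $e^{-\chi_1n-o(n)}$.

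For large $j$, the set $2W$ lies in the image of the region where $h_*$ is a translation. For $z\in2W$, put $z^{in}=g^{-nq}(z)$ and $z^{out}=g^{t+n'q}(z)$. The orbit segment between these points has length $k_0=(n+n')q+t$ and meets $B$ only at $z$. Hence it is given by the affine model:
\begin{equation}\label{e:inout}
z^{in}=\big((D^*)^n(x_j+\xi),\ c+\sigma\big),\qquad z^{out}=\big(c'+u,\ D^{n'}(y_j+\eta')\big),
\end{equation}
where $\eta'$ is the second component of $\Gamma(\xi,\eta)$. For $A\subset 2W$ we write $A^{in}=g^{-nq}(A)$. Let
\[
E=\{z\in W:\ z^{in}\in P^u,\ z^{out}\in P^s\}.
\]

\begin{lemma}\label{l:good}
For large $j$, we have $\mu(W\setminus E)\le\eps_0\mu(W)$.
\end{lemma}

\begin{proof}
Fix $(s,u^\perp)$ and let $\sigma$ vary. By \eqref{e:coord} and \eqref{e:inout}, the points $z^{in}$ form an affine disk that converges to $\{0\}\times B(c,r)$, uniformly in $(s,u^\perp)$. By \ref{P4} and \eqref{e:dens}, for large $j$ the set of $\sigma$ with $z^{in}\notin P^u$ has volume at most $2\eps_1r^d$.

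Next use the coordinates $(s,\sigma^\perp,u)$, where $\sigma^\perp$ is the component of $\sigma$ orthogonal to $e$. The change of coordinates has Jacobian $|e|\in[1,K]$, and $|u|\le(K+1)r$ on $W$. For fixed $(s,\sigma^\perp)$, the points $z^{out}$ lie on an affine disk that converges to $B(c',(K+1)r)\times\{0\}$. So the set of $u$ with $z^{out}\notin P^s$ has volume at most $2\eps_1r^d$. The lemma follows from Fubini's theorem and the choice of $\eps_1$.
\end{proof}

\subsection{Returns}
The next estimate says that visits to $E$ do not cluster. It is essential that the constant depends only on the dimension. Put
\[
C_d=16\cdot12^d,\qquad T=\Big\lfloor\frac{\eps_0\,\mu(\Lambda)}{C_d\,\mu(W)}\Big\rfloor .
\]
Note that $T$ is exponentially large in $n$, so $k_0=o(T)$.

\begin{lemma}\label{l:return}
For large $j$,
\[
\sum_{k=1}^T\mu(E\cap g^{-k}E)\le C_d\,\frac{T\mu(W)^2}{\mu(\Lambda)}\le\eps_0\mu(W).
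\]
\end{lemma}

\begin{proof}
We may replace $E$ by $E^{in}$. Every point of $W^{in}$ is within $Cr+o(1)$ of $(0,c_*)$. By the affine model, its iterates of order $0<k<k_0$ are within $Cr+o(1)$ of $Y$. By (i) and (ii), the terms with $k<k_0$ vanish.

The slices of $W^{in}$ by the planes $y=\text{const}$, $|y-c|\le r$, all have the same $d$-volume. Let $p_0$ be this volume divided by the volume of $\{|x|\le r_1\}$. Then
\begin{equation}\label{e:p0}
p_0\,\mu(\cB)=3^d\mu(W).
\end{equation}
Along an unstable disk of $P^u$, the coordinate $\sigma$ is a function of $\xi$ with exponentially small derivative. So the map
\[
\xi\mapsto\big(\langle\xi,v\rangle,\ \mathsf a\xi+\mathsf N\sigma(\xi)\big)
\]
is $C^1$-close to a fixed isomorphism. By \eqref{e:coord}, the part of the disk inside $W^{in}$ projects to a set of $x$ whose volume is at most twice that of a slice. By (iii), the conditional probability of $W^{in}$ on each disk is at most $4p_0$.

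For $k_0\le k\le T$, let $\Omega_k$ be the union of the sets $g^{-k}(\Delta)$ that meet $E^{in}$, where $\Delta$ ranges over the disks of $P^u$. Since $E^{in}\subset P^u\cap W^{in}$, disintegration along the disks gives
\begin{equation}\label{e:Omega}
\mu(E^{in}\cap g^{-k}E^{in})\le4p_0\,\mu(\Omega_k).
\end{equation}

Let $w\in\Omega_k$. Then $g^kw\in\cB$, and by (iii) there is $z\in E$ with
\begin{equation}\label{e:shadow}
\dist(g^iw,\,g^iz^{in})\le Cr_1e^{-\lambda_d(k-i)/2}\qquad(0\le i\le k).
\end{equation}
So $w$ follows the same passage as $z^{in}$. Taking $i=0$, $i=k_0$ and $i=nq$, we see that its coordinates $\sigma$ and $u$ differ from those of $z$ by at most $r$, and its coordinate $s$ by at most $\ell_j^2$. Thus $\Omega_k\subset(2W)^{in}$.

Now fix $w$, and suppose that it belongs to some $\Omega_k$ with $k\le T$. Apply \eqref{e:shadow} with the largest such $k$. Since $\varphi$ is Lipschitz, the number of sets $\Omega_{k'}$, $k'\le T$, that contain $w$ is at most
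\[
\sum_{i\le k}\varphi(g^iw)\le\sum_{i\le T}\varphi(g^iz^{in})+C\le\frac{4T\mu(\cB)}{\mu(\Lambda)}.
\]
The last inequality follows from (iv), because $z^{out}\in P^s$ and $k_0=o(T)$. As $\mu(2W)=4^d\mu(W)$, we obtain
\[
\sum_k\mu(\Omega_k)\le4^d\mu(W)\cdot\frac{4T\mu(\cB)}{\mu(\Lambda)}.
\]
Together with \eqref{e:p0} and \eqref{e:Omega}, this proves the lemma.
\end{proof}

\subsection{The perturbation}
Choose $\chi'$ with $\chi_1<\chi'<2\chi_d/\beta$, and put $\delta=e^{-\chi'n}$. Let $S$ be the union of the cubes of a grid of side $\delta$ that are contained in $W$. Since $W$ is convex and contains a ball much larger than $\delta$, we have $\mu(S)\ge(1-\eps_0)\mu(W)$ for large $j$.

For $z\in E$, let $F^u(z)$ be the image of the tangent space to the unstable disk at $z^{in}$. Let $F^s(z)$ be the preimage of the tangent space to the stable disk at $z^{out}$. By Lemma \ref{l:holder}, those tangent spaces are graphs of bounded $\beta$-H\"older fields $\Psi,\Psi'$ of symmetric matrices. Therefore $F^u$ is the graph of $D^n\Psi(z^{in})(D^*)^n$ over $\R^d\times\{0\}$, and $\Gamma F^s$ is the graph of $(D^*)^{n'}\Psi'(z^{out})D^{n'}$ over $\{0\}\times\R^d$.

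These two matrix fields have norm at most $e^{-2\chi_dn+o(n)}\le\delta^\beta$. As functions of $z$, they have $\beta$-H\"older constant at most $e^{(-2\chi_d+\beta\chi_1)n+o(n)}\le1$. Extend them entry by entry to $W$, keeping these bounds up to a constant. The spaces $\R^d\times\{0\}$ and $\Gamma^{-1}(\{0\}\times\R^d)$ both contain $(v,0)$, so $\Theta(F^u,F^s)\le C\delta^\beta$ on $W$.

Put $m=\lfloor T/2\rfloor$. Apply Proposition \ref{p:match} in every cube of $S$, with
\[
\zeta=(\sup\|Dg\|)^{-2dm}.
\]
Let $h$ be the resulting diffeomorphism, and $g_j=g\circ h$. Then $h$ preserves $S$, and $g_j\to g$ in $\Da$.

Call a point of $S\cap E$ \emph{free} if its $g$-orbit does not meet $S$ at any time $0<|i|\le T$. If a point of $S\cap E$ is not free, then its first return to $S$, forward or backward, occurs within time $T$ and lies in $S\setminus E$ or in $E$. The return map preserves $\mu$. So Lemmas \ref{l:good} and \ref{l:return} show that the points of $S$ which are not free have measure at most $5\eps_0\mu(W)$.

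Let $Z$ be the set of $z\in S$ such that $z$ and $h(z)$ are free and the inequality for $\Theta$ in Proposition \ref{p:match} holds at $z$. For large $j$,
\begin{equation}\label{e:Z}
\mu(Z)\ge(1-12\eps_0)\mu(W)\ge\frac{\mu(W)}2,\qquad m\,\mu(Z)\ge\frac{\eps_0\,\mu(\Lambda)}{5C_d}.
\end{equation}
For $z\in Z$ and $0<i\le T$, we have $g_j^{-i}(z)=g^{-i}(z)\notin S$ and $g_j^i(z)=g^i(h(z))\notin S$. In particular the sets $g_j^i(Z)$, $-m\le i<m$, are pairwise disjoint.

\begin{lemma}\label{l:cancel}
Uniformly for $z\in Z$,
\[
\log\|\wedge^dDg_j^{2m}(g_j^{-m}z)\|\le(2\Sigma_d-2\lambda_d+3\eps)m+o(m),
\]
and $\log\|\wedge^dDg_j^{\pm m}(z)\|\ge(\Sigma_d-\eps)m-o(m)$.
\end{lemma}

\begin{proof}
The derivative in the first inequality is $A_2RA_1$, where
\[
A_1=Dg^m(g^{-m}z),\qquad R=Dh(z),\qquad A_2=Dg^m(h(z)).
\]
The points $z$ and $h(z)$ belong to $E$, and $k_0=o(m)$. So the estimates \eqref{e:pesin} hold for $A_1^{-1}$ with $F^u(z)$, and for $A_2$ with $F^s(h(z))$, up to factors $e^{o(m)}$. This gives the lower bounds.

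By the choice of $\zeta$, we may replace $R$ by a nearby matrix for which $RF^u(z)$ meets $F^s(h(z))$. This changes $\wedge^d(A_2RA_1)$ by a bounded amount. Put $b=\Sigma_d-2\lambda_d+2\eps$, and let $\Omega$ be a unit $d$-vector spanning $F^u(z)$. Since $RF^u(z)$ contains a vector of $F^s(h(z))$,
\[
|\wedge^d(A_2R)\,\Omega|\le C\,\|A_2|F^s\|\,\|\wedge^{d-1}A_2\|\le e^{bm+o(m)}.
\]

Take an orthonormal basis at $z$ whose first $d$ vectors span $F^u(z)$, and let $\Xi$ be a unit $d$-vector at $g^{-m}z$. Every coordinate of $\wedge^dA_1\,\Xi$, except the one along $\Omega$, has the form
\[
\pm(\wedge^dA_1\,\Xi)\wedge\Xi'=\pm\,\Xi\wedge(\wedge^dA_1^{-1}\,\Xi'),
\]
where $\Xi'$ is a product of basis vectors, at least one of them in $F^u(z)$. These coordinates are bounded by
\[
\|A_1^{-1}|F^u\|\,\|\wedge^{d-1}A_1^{-1}\|\le e^{bm+o(m)}.
\]
It follows that
\[
\|\wedge^d(A_2RA_1)\|\le\big(\|\wedge^dA_1\|+\|\wedge^dA_2\|\big)\,e^{bm+o(m)}\le e^{(\Sigma_d+\eps+b)m+o(m)}.\qedhere
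\]
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:loss}]
Fix $N$ and let $\phi=\phi_d^N(g_j,\cdot)\ge0$. Cutting an orbit segment into blocks of length $N$, and averaging over the position of the first cut, gives
\begin{equation}\label{e:sub}
\log\|\wedge^dDg_j^k(x)\|\le\sum_{i=0}^{k-1}\phi(g_j^ix)+CN\qquad(x\in M,\ k\ge0),
\end{equation}
with $C$ independent of $j$. Let $z\in Z$. Apply \eqref{e:sub} to the two halves of the segment $g_j^i(z)$, $-m\le i<m$, and use Lemma \ref{l:cancel}. Since $\eps<\lambda_d/6$, for large $j$ we get
\[
\log\|\wedge^dDg_j^{2m}(g_j^{-m}z)\|\le\sum_{i=-m}^{m-1}\phi(g_j^iz)-\lambda_dm-CN .
\]
Decompose a long orbit of $g_j$ into these disjoint segments and the segments between them, and apply \eqref{e:sub} to the latter. Birkhoff's theorem then gives
\[
L(g_j)\le\int\phi_d^N(g_j,x)\,d\mu-\lambda_d\,m\,\mu(Z).
\]
Let $j\to\infty$ and then $N\to\infty$. By \eqref{e:Z},
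\[
\limsup_jL(g_j)\le L(g)-\frac{\eps_0}{5C_d}\,\lambda_d\,\mu(\Lambda).
\]
Since $\lambda_d>\chi$ and $\mu(\Lambda)\ge m_0$, the proposition holds with $c_d=\eps_0/(5C_d)$.
\end{proof}

\section{Proof of the theorems}

\subsection{Theorem C}
By Lemma \ref{l:green}(b), there are transverse homoclinic orbits of $\cO$ with $G$ arbitrarily large. Proposition \ref{p:tan} gives the required perturbations, because $-1+5\alpha/2<0$. \qed

\subsection{Theorem B}
Take $\cO$, $m_0$, $\chi$ and $\cU$ from Proposition \ref{p:unif}. By Lemma \ref{l:usc} we can shrink $\cU$ so that the oscillation of $L$ on $\cU$ is less than $c_d\chi m_0/2$. By Proposition \ref{p:loss}, no smooth $g\in\cU$ has a homoclinic tangency associated with $\cO_g$. By \ref{P2}, $\mu(H(\cO_g))\ge\mu(\Lambda(\cO_g))\ge m_0$. \qed

\subsection{Theorem A and the Corollary}
The set $\mathcal A$ of Anosov maps is open in $\Da$, so its boundary is nowhere dense. Hence $\cR=\cR_\alpha\setminus\partial\mathcal A$ is residual.

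Let $f\in\cR$, and suppose that $2\lambda_d>\alpha\lambda_1$ on a set of positive measure. Let $\cO$ and $\cU$ be given by Theorem B, and let $g\in\cU$ be smooth. By Theorem C, the class $H(\cO_g)$ is hyperbolic, since otherwise there would be a tangency for some smooth map in $\cU$. This class has positive volume, so $g$ is Anosov by \ref{P5}. Smooth maps are dense in $\cU$, so $f\in\overline{\mathcal A}$. As $f\notin\partial\mathcal A$, the map $f$ is Anosov. This proves Theorem A.

For the Corollary, take $f_k\in\cR\setminus\mathcal A$ converging to $f$. They satisfy
\[
2\int\lambda_d(f_k,x)\,d\mu\le\alpha\int\lambda_1(f_k,x)\,d\mu .
\]
By Lemma \ref{l:usc}, there are smooth $g_k\to f$ satisfying the same inequality up to an error $1/k$. The first assertion follows from the upper semicontinuity of $\int\lambda_1\,d\mu$. Since $\int\Sigma_{d-1}\,d\mu$ is also upper semicontinuous,
\[
\limsup_kL(g_k)\le L(f)-\int\Big(\lambda_d(f,x)-\frac\alpha2\lambda_1(f,x)\Big)\,d\mu ,
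\]
which gives the second assertion. \qed

\end{document}
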